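# Latent Variable Models with Proportionally Many Factors: Exact Evidence and the Factorization Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mean-field and TAP approximations describe Bayesian latent variable models when the number $K$ of latent factors is small compared with the dimension. We study topic models and mixed membership models with Gaussian noise when $K$ is proportional to the dimension and the factors have independent non-Gaussian entries. We prove that recovery of the factors and loss of Gaussian universality occur at the same phase boundary. On one side, no estimator correlates with a positive fraction of the factors, the log evidence is to leading order an explicit function of the spectrum of the data, and the mutual information and Bayes denoiser are those of a Gaussian prior. On the other side, along a subsequence of sizes, the factors are weakly recoverable and the spectral formula fails. Both phases occur for every non-Gaussian prior with finite moments. This establishes the denoising–factorization transition conjectured by Barbier, Camilli, Ko and Okajima. The evidence formula extends to latent Dirichlet allocation with unknown topics.

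## 1. Introduction

A central difficulty in Bayesian latent variable models is to compute the evidence, the normalizing constant of the posterior. Mean-field variational inference (MFVI) replaces it by an optimization over product measures. Zhong, Mukherjee and Sen [28] proved sharp bounds on the error of MFVI for latent Dirichlet allocation (LDA) and the mixed membership stochastic blockmodel. Up to a logarithm, their bounds equal the number of global latent variables. They leave open what should replace MFVI when this number is comparable to the number of observations, and they suggest the Thouless–Anderson–Palmer (TAP) correction.

We take up this question for Gaussian-noise versions of the two models, and then for LDA with unknown topics. In each case the number of global latent variables and the number of entries of the data matrix are both of order $K^2$. We assume throughout that the data are drawn from the model.

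Fix laws $\mu,\mu'$ on $\mathbb R$ with mean $0$, variance $1$ and all moments finite, and assume that $\mu$ is not Gaussian. Fix $\beta,\tau,t>0$.

**Topic model.** There are $D=\lfloor\beta K\rfloor$ documents and a vocabulary of size $V=\lfloor\tau K\rfloor$. The weights $W\in\mathbb R^{D\times K}$ and topics $H\in\mathbb R^{V\times K}$ have independent entries with laws $\mu$ and $\mu'$. We observe
$$Y=S+\sqrt t\,Z,\qquad S=WH^\top/\sqrt K,$$
where $Z$ has independent standard Gaussian entries. This is a proportional-rank form of the topic model in [11], also known as dictionary learning.

**Mixed membership model.** There are $n=\lfloor\beta K\rfloor$ nodes, whose centered memberships $X\in\mathbb R^{n\times K}$ have independent entries with law $\mu$. We observe
$$Y=S+\sqrt t\,Z,\qquad S=XX^\top/\sqrt K,$$
where $Z$ is symmetric, with independent $N(0,1)$ entries above the diagonal and $N(0,2)$ entries on it. In this model we write $W=H=X$.

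### 1.1. General setup

Let $P$ be the law of $Y$ and $p$ its density, so that $\log p(Y)$ is the log evidence. Let $P_G$ be the law of $Y$ when all priors are standard Gaussian. Define
$$\Delta_K(\beta,t):=K^{-2}\,\mathrm{D_{KL}}(P\,\|\,P_G).$$

The factors can only be identified up to relabeling, so we measure recovery by
$$R_K(\beta,t):=\sup_v\ \frac1K\,\mathbb E\,\big\|H^\top v/\sqrt K\big\|_4^4 .$$
Here $\|\cdot\|_q$ is the entrywise $\ell^q$ norm, and $v=v(Y)$ ranges over estimators with the shape of $H$ and $\|v\|_{\rm op}\le1$. Thus $R_K\to0$ means that, for every estimator, only $o(K)$ pairs of a true and an estimated column have correlation bounded away from zero.

Finally, let $\mathcal J$ be the Jacobian of the spectral decomposition. In the topic model, with $r=\min(D,V)$ and singular values $\sigma_1\ge\dots\ge\sigma_r$,
$$\mathcal J(y)=\frac{2^r\pi^{(D+V)r/2}}{\Gamma_r(D/2)\Gamma_r(V/2)}\prod_i\sigma_i^{|D-V|}\prod_{i<j}(\sigma_i^2-\sigma_j^2).$$
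In the mixed membership model, with $r=n$ and eigenvalues $\sigma_1\ge\dots\ge\sigma_n$,
$$\mathcal J(y)=\frac{\pi^{n^2/2}}{\Gamma_n(n/2)}\prod_{i<j}(\sigma_i-\sigma_j).$$
Here $\Gamma_r$ is the multivariate gamma function. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean structure on data matrices in which $Z$ is standard Gaussian. All limits are as $K\to\infty$.

### 1.2. The factorization transition

The three theorems of this subsection hold for both models. The first is our main result.

**Theorem 1.1.** *The following hold along any sequence $K\to\infty$.*

*(a) If $R_K(\beta,s)\to0$, then $\Delta_K(\beta,t)\to0$ for every $t>s$.*

*(b) If $\Delta_K(\beta,t)\to0$, then $R_K(\beta',t)\to0$ for every $\beta'<\beta$.*

Hence the parameter sets $\{\Delta_K\to0\}$ and $\{R_K\to0\}$ have the same interior $\mathcal U$, which we call the *universal phase*. By data processing, $\Delta_K$ increases with $\beta$ and decreases with $t$. So $\mathcal U$ is the region below the graph of a nondecreasing function $\beta_c(t)$. Outside the closure of $\mathcal U$, both $\limsup\Delta_K$ and $\limsup R_K$ are positive.

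Let $\mathcal I$ and $\mathcal I_G$ be the mutual information between $S$ and $Y$ under the true and the Gaussian priors. Let $\hat S_s$ and $\hat S^G_s$ be the corresponding posterior mean functions at noise level $s$, and put $Y_s=S+\sqrt s\,Z$.

**Theorem 1.2.** *For all $\beta,t>0$:*

*(a) $\mathbb E\,|\log p(Y)+\log\mathcal J(Y)|=K^2\Delta_K+o(K^2)$;*

*(b) $\mathcal I_G-\mathcal I=K^2\Delta_K+o(K^2)$;*

*(c) $\displaystyle\int_t^\infty\mathbb E\,\|\hat S_s(Y_s)-\hat S_s^G(Y_s)\|^2\,\frac{ds}{2s^2}=K^2\Delta_K$.*

Throughout $\mathcal U$, the log evidence is therefore $-\log\mathcal J(Y)+o(K^2)$, which takes one spectral decomposition to compute. The estimator $\hat S^G$ only shrinks the spectrum of $Y$, and (c) says that it is asymptotically Bayes optimal in $\mathcal U$, on average over the noise level. By Theorem 1.1, none of these conclusions extends beyond the closure of $\mathcal U$.

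Both phases are nonempty. For $x\sim\mu$ and an independent $z\sim N(0,1)$, set
$$\Psi(\gamma):=\mathrm{D_{KL}}\big(\mathrm{Law}(\sqrt\gamma\,x+z)\,\|\,N(0,1)\big),\qquad \kappa:=\sup_{\gamma>0}4\Psi(\gamma)/\gamma^2 .$$
Define $\Psi'$ and $\kappa'$ from $\mu'$ in the same way. The function $\Psi$ and its derivative vanish at $0$, and its second derivative is half the expected squared posterior variance [12]. Hence $1\le\kappa\le\mathbb Ex^4$. In particular, $\kappa=1$ for the uniform law on $\{\pm1\}$.

**Theorem 1.3.**

*(a) We have $(\beta,t)\in\mathcal U$ if $\beta\tau\kappa\kappa'<t^2$ in the topic model, and if $\beta\kappa<t$ in the mixed membership model.*

*(b) For every $t$, we have $\liminf\Delta_K>0$ when $\beta$ is large enough. Thus $0<\beta_c(t)<\infty$.*

*(c) If the priors have finite support, then for every $\beta$ we have $\liminf\Delta_K>0$ when $t$ is small enough.*

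**Remark 1.1 (The TAP correction).** At its uninformative fixed point, the TAP approximation of [14] treats the entries of $Y$ as independent Gaussians. This corresponds to the law $P_0$ of $\mathbb ES+\sqrt{1+t}\,Z$, and it misses the evidence by order $K^2$. Indeed, the limiting spectral laws of $(Y-\mathbb ES)/\sqrt K$ under $P$ and $P_0$ differ, in the fourth moment for the topic model and in the third for the mixed membership model. The Hoffman–Wielandt inequality and Talagrand's inequality [24] then give $\mathrm{D_{KL}}(P\|P_0)\ge cK^2$.

### 1.3. Latent Dirichlet allocation

Fix $a,b>0$, and let $D,V$ be as above. Draw independent topic proportions $\pi_d\sim\mathrm{Dir}(a,\dots,a)$ on $[K]$ and topics $\eta_k\sim\mathrm{Dir}(b,\dots,b)$ on $[V]$. Let document lengths be Poisson with mean $L=abKV/t$. Given the latent variables, the word counts are then independent, with
$$N_{dv}\sim\mathrm{Poisson}\Big(L\sum_k\pi_{dk}\eta_{kv}\Big).$$
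Let $\mathbb P(N)$ be the marginal probability of the count matrix. Obtain $N^\circ$ from $N$ by subtracting $L/V$ from each entry and adding independent uniform variables on $[-\frac12,\frac12]$.

**Theorem 1.4.** *Let $\Delta_K$ refer to the topic model whose priors are the standardized $\mathrm{Gamma}(a)$ and $\mathrm{Gamma}(b)$ laws. Then*
$$\mathbb E\,|\log\mathbb P(N)+\log\mathcal J(N^\circ)|=K^2\Delta_K(\beta,t)+o(K^2).$$
*In particular, the left side is $o(K^2)$ throughout $\mathcal U$, which contains the region $t^2>\beta\tau(3+6/a)(3+6/b)$.*

### 1.4. Contributions

To our knowledge, no exact formula for the evidence or mutual information had been proved at proportional rank for independent non-Gaussian entries, at any noise level. We obtain one on a full phase, and we identify the boundary of that phase with the onset of recovery.

The main new step bounds the failure of rotation invariance of $P$ by the *cubes* of the overlaps between two posterior samples. At proportional rank the squared overlaps sum to order $K$ even when nothing is recoverable. The cubes sum to $o(K)$ in exactly that case.

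We do not compute the evidence beyond the boundary, and we do not give a closed form for $\beta_c$.

### 1.5. Related work

For fixed $K$, the limiting evidence is known [16, 19], and there are extensions to slowly growing rank [4]. Ghorbani, Javadi and Montanari [11] showed that MFVI is unstable for topic models and proposed a TAP correction. Rigorous TAP results for rank-one and linear models include [7, 8, 17].

At proportional rank, a TAP and replica solution was proposed in [14], and later work argued that it is not exact [5, 18]. The rotation-invariant case, which includes Gaussian priors, can be solved by spherical integrals and spectral shrinkage [6, 18, 21, 25]. Semerjian [23] gave evidence that this shrinkage remains optimal among low-degree polynomial estimators for other priors.

The closest work is that of Barbier, Camilli, Ko and Okajima [3]. From simulations and non-rigorous calculations for the symmetric model, they conjectured a phase in which spectral denoising is Bayes optimal, followed by one in which universality fails and factorization becomes possible. Theorems 1.1–1.3 prove this picture. They do not address the formula proposed in [3] for the second phase, or its conjectured computational hardness.

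Our proofs use several known ideas. The commutator in Appendix A is a matrix form of Voiculescu's liberation gradient [27], and Hiai and Ueda [13] combined it with the log-Sobolev inequality on a compact group. Approximate Gaussian integration by parts is standard in random matrix theory [15]. Identifying factors through Cramér's theorem [10] is the principle behind independent component analysis [9].

### 1.6. Organization

Section 2 states three general results and explains the strategy. Section 3 derives Theorems 1.1–1.4 from them, and Section 4 discusses open problems. The general results are proved in Appendices A–C.

## 2. Main results in a common framework

### 2.1. Main results

In the topic model, stack $W$ and $H$ into one matrix $X$ with $n=D+V$ rows, and identify a data matrix $y$ with $\begin{pmatrix}0&y\\y^\top&0\end{pmatrix}$. The rows form two *blocks*, and a pair of indices is *observed* when its members lie in different blocks. The mixed membership model has one block, and all pairs are observed. In both cases $\langle y,y'\rangle=\frac12\operatorname{tr}(yy')$.

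Let $\mathsf G$ be the group of block-diagonal orthogonal matrices, acting by $y\mapsto gyg^\top$. For a law $P'$ on data matrices, let $\bar P'$ be its average over $\mathsf G$. With $h$ denoting differential entropy, define the *asymmetry*
$$A(P'):=\mathrm{D_{KL}}(P'\,\|\,\bar P')=h(\bar P')-h(P').$$

Constants may depend on the fixed parameters but not on $K$. We use two standard facts about matrices of independent standardized entries [2, 22]. First, $\mathbb E\|X\|_{\rm op}^q\le C_qK^{q/2}$ for every $q$. Second, an $m\times m'$ such matrix with $m\asymp m'$ has operator norm at most $2(\sqrt m+\sqrt{m'})$ with probability tending to one.

**Proposition 2.1 (Upper bound on the asymmetry).** *For $0<s<t$ and $\eta>0$ there is $C_\eta$ such that, at noise level $t$,*
$$K^{-2}A(P)\le\eta+C_\eta R_K(\beta,s)^{1/4}+o(1).$$

For the converse, let $I,J$ be disjoint index sets such that all pairs in $I\times J$ are observed and the rows in $I$ have prior $\mu$. Put $m=|I|$, and assume that $m/K$ and $|J|/K$ have positive limits.

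**Proposition 2.2 (A test on held-out rows).** *Let $v\in\mathbb R^{J\times K}$ be random, with $\|v\|_{\rm op}\le1$ and $(v,X_J)$ independent of $(X_I,Z_{IJ})$. Suppose that $\mathbb E\|X_J^\top v/\sqrt K\|_4^4\ge\rho K$ for some $\rho>0$. Then, for large $K$, there is a function $T$ such that*
$$\int_{SO(m)}e^{T(OB,v_0)}\,dO\le1\quad\text{for all }B\text{ and all }\|v_0\|_{\rm op}\le1,\qquad \mathbb E\,T(Y_{IJ},v)\ge\frac{c\,Km^2}{m+K}.$$
*The constant $c>0$ does not depend on $\lim m/K$.*

Call a law *regular* if it is the law of $S_1+\sqrt t\,Z$, with $S_1$ independent of $Z$ and $\mathbb E\|S_1\|^2=O(K^2)$. Say that $P'$ is *close* to this law if $Y'\sim P'$ can be coupled with $S_1$ so that
$$\mathbb E\,\mathrm{D_{KL}}\big(\mathrm{Law}(Y'\mid S_1)\,\|\,N(S_1,t\,\mathrm{Id})\big)=o(K^2).$$
By convexity, this holds if $Y'=S_2+\sqrt t\,Z$ with $\mathbb E\|S_1-S_2\|^2=o(K^2)$.

**Lemma 2.3.** *Let $P_1$ be regular, and let $Y'$ have a law $P'$ that is close to $P_1$, with density $p'$.*

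*(a) $h(P')=h(P_1)+o(K^2)$ and $A(P')=A(P_1)+o(K^2)$.*

*(b) $\mathbb E|\log p'(Y')+\log\mathcal J(Y')|=A(P_1)+o(K^2)$.*

*(c) In both models, $\bar P$ is close to $P_G$, and $K^2\Delta_K=A(P)+o(K^2)$.*

### 2.2. Overview of the proof strategy

The limiting spectrum of $Y$ does not depend on the prior, so the only question is whether $P$ is nearly rotation invariant. A log-Sobolev inequality reduces this to bounding the score of $P$ along rotations. That score is a sum, over the entries $X_{ik}$, of errors in Gaussian integration by parts.

Each error vanishes on functions that are affine in $X_{ik}$. To exploit this, we split off a small part of the noise and represent a change of $X_{ik}$ by a Gaussian likelihood ratio. The inner product of two such ratios is the exponential of an overlap, and the integration-by-parts error removes its constant and linear terms. The rotation supplies one further overlap, which gives the third power.

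Conversely, if a factor can be estimated, then held-out rows projected on the estimate have a non-Gaussian law. Under a rotation-invariant law, this happens for a positive fraction of the factors with probability at most $e^{-cK^2}$.

## 3. Proofs of Theorems 1.1–1.4

### 3.1. Proofs of Theorems 1.1 and 1.2

Theorem 1.1(a) follows from Proposition 2.1 and Lemma 2.3(c).

For Theorem 1.1(b), suppose that $R_K(\beta',t)\ge2\rho>0$ along a subsequence. In the model with parameter $\beta$, let $I$ consist of the last $\lfloor\beta K\rfloor-\lfloor\beta'K\rfloor$ documents or nodes. Let $J$ be the vocabulary or the remaining nodes. Deleting the indices in $I$ leaves a sample from the model with parameter $\beta'$, from which we compute an estimator $v$ satisfying the hypotheses of Proposition 2.2. Rotations of the indices in $I$ preserve $P_G$ and leave $v$ unchanged, so $\mathbb E_{P_G}e^T\le1$. The Donsker–Varadhan inequality gives $\mathrm{D_{KL}}(P\|P_G)\ge\mathbb ET\ge c'K^2$ along the subsequence.

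Theorem 1.2(a) is Lemma 2.3(b) and (c) with $P'=P_1=P$. For (b), Lemma 2.3(a) and (c) give
$$\mathcal I_G-\mathcal I=h(P_G)-h(P)=A(P)+o(K^2).$$
Part (c) is Verdú's identity for mismatched estimation [26]. It states that the derivative of $\mathrm{D_{KL}}(P\|P_G)$ in $1/t$ equals $\frac12\mathbb E\|\hat S_t(Y_t)-\hat S^G_t(Y_t)\|^2$. ∎

### 3.2. Proof of Theorem 1.3

**Step 1: One factor.** Write $W_k,H_k$ for the $k$th columns, and put $S_k=W_kH_k^\top/\sqrt K$. Let
$$F_K(s)=\mathrm{D_{KL}}\big(\mathrm{Law}(S_k+\sqrt s\,Z)\,\|\,\mathrm{Law}(\sqrt s\,Z)\big).$$
By the rank-one formulas [19, 16], $F_K(s)/K$ converges in the two models to
$$\sup_{q'\ge0}\inf_{q\ge0}\Big\{\beta\Psi\Big(\frac{\tau q'}s\Big)+\tau\Psi'\Big(\frac{\beta q}s\Big)-\frac{\beta\tau qq'}{2s}\Big\}\qquad\text{and}\qquad\beta\sup_{q\ge0}\Big\{\Psi\Big(\frac{\beta q}s\Big)-\frac{\beta q^2}{4s}\Big\}.$$
In the symmetric case the diagonal contributes only $O(1)$ to $F_K$. Substitute the bounds $\Psi(\gamma)\le\kappa\gamma^2/4$ and $\Psi'(\gamma)\le\kappa'\gamma^2/4$. The two limits then vanish when $\beta\tau\kappa\kappa'\le s^2$ and $\beta\kappa\le s$, respectively. Under the hypothesis of (a), we can therefore fix $s<t$ with $F_K(s)=o(K)$.

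**Step 2: Proof of (a).** Fix an estimator $v$ and an index $k$. Let $\ell^*$ maximize $|H_k^\top v_\ell|$, and put $u=v_{\ell^*}$. Define $t'$ by $1/s=1/t+1/t'$, and let $Y'=S_k+\sqrt{t'}Z'$ with fresh noise $Z'$. Let $\mathcal F$ be generated by $Y$ and all columns of $X$ other than the $k$th.

Two observations of $S_k$ at noise levels $t$ and $t'$ are equivalent to one at level $s$. The chain rule thus gives
$$\mathbb E\,\mathrm{D_{KL}}\big(\mathrm{Law}(Y'\mid\mathcal F,\ell^*)\,\|\,\mathrm{Law}(\sqrt{t'}Z')\big)\le F_K(s)+\log K=o(K).$$
Let $f(y)=|yu|^2-t'\,\mathbb E_{Z'}|Z'u|^2$. Given $u$, the vector $Z'u$ is Gaussian with covariance at most $2\,\mathrm{Id}$. Hence $\log\mathbb E_{Z'}e^{\theta f(\sqrt{t'}Z')}\le C\theta^2K$ for small $\theta>0$. Also $\mathbb Ef(Y')=\mathbb E|S_ku|^2$. By Donsker–Varadhan,
$$\theta\,\mathbb E\big[|W_k|^2(H_k^\top u)^2/K\big]\le o(K)+C\theta^2K .$$
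Since $\theta$ is arbitrary and $|W_k|^2/K\to\beta$, we get $(H_k^\top u)^2/K\to0$ in probability, uniformly in $k$ and $v$. Finally,
$$\sum_\ell(H_k^\top v_\ell)^4/K^2\le(H_k^\top u)^2|H_k|^2/K^2\le|H_k|^4/K^2,$$
and the last variable is uniformly integrable. Thus $R_K\to0$. The condition in (a) is open, so $(\beta,t)\in\mathcal U$.

**Step 3: Proof of (b).** Let $J$ be the vocabulary or the first $K$ nodes, and let $I$ be its complement. Apply $x\mapsto\mathbf 1_{x>0}-\mathbb P(x>0)$ to the entries of $X_J$, and divide by $C\sqrt K$. Call the result $v$, replacing it by $0$ if its operator norm exceeds $1$. For large $C$ this replacement has probability $o(1)$. The diagonal entries of $X_J^\top v/\sqrt K$ converge in probability to a positive constant, so Proposition 2.2 applies with $\rho$ independent of $\beta$.

The matrix $v$ takes at most $2^{|J|K}$ values. Applying Donsker–Varadhan to the maximum of $T(Y_{IJ},\cdot)$ over these values gives
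$$\mathrm{D_{KL}}(P\|P_G)\ge\frac{cKm^2}{m+K}-|J|K\log2 .$$
This is at least $K^2$ when $\beta$ is large.

**Step 4: Proof of (c).** For priors with finite support, $\mathcal I\le CK^2$ uniformly in $t$. For $I,J$ as in Proposition 2.2, the Marchenko–Pastur law gives, in the Gaussian model,
$$\mathcal I_G\ge I(X_I;Y_{IJ}\mid X_J)=\frac m2\,\mathbb E\log\det\Big(\mathrm{Id}+\frac{X_J^\top X_J}{tK}\Big)\ge cK^2\log\frac1t$$
for small $t$ and large $K$. Now apply Theorem 1.2(b). ∎

### 3.3. Proof of Theorem 1.4

Put $\tilde W_{dk}=\sqrt a\,(K\pi_{dk}-1)$ and $\tilde H_{vk}=\sqrt b\,(V\eta_{kv}-1)$. Let $\lambda=L/V$ and $\varsigma=\sqrt{\lambda/t}$. Since the rows of $\tilde W$ sum to zero, the Poisson means are $\lambda_{dv}=\lambda+\varsigma\tilde S_{dv}$, where
$$\tilde S=\tilde W\tilde H^\top/\sqrt K+\mathbf 1u^\top,\qquad u=\sqrt{a/K}\,\tilde H\mathbf 1 .$$
The columns of $\tilde H$ are independent and centered, so $\mathbb E|u|^2=O(K)$.

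**Step 1: From Dirichlet to Gamma.** Represent each Dirichlet vector by normalized Gamma variables, and let $W,H$ be their standardizations. If $\bar w_d$ is the mean of row $d$ of $W$, then
$$W_{dk}=\tilde W_{dk}(1+\bar w_d/\sqrt a)+\bar w_d .$$
The entries of $\tilde W$ have bounded moments, so $\mathbb E(W_{dk}-\tilde W_{dk})^4=O(K^{-2})$. The same holds for $H$, using column means. With the operator norm bounds, this gives $\mathbb E\|S-\tilde W\tilde H^\top/\sqrt K\|^2=O(K)$, where $S=WH^\top/\sqrt K$.

**Step 2: The rank-one term.** Round both vectors in $\mathbf 1u^\top$ to the grid $K^{-3}\mathbb Z$. The resulting matrix $M_0$ has Shannon entropy $O(K\log K)$, and $\mathbb E\|\mathbf 1u^\top-M_0\|^2=o(1)$. Adding $M_0$ changes a differential entropy by at most that Shannon entropy. The same argument applies after a Haar rotation. Together with Step 1 and Lemma 2.3(a), this shows that the law $\tilde P$ of $\tilde S+\sqrt t\,Z$ is regular and satisfies $A(\tilde P)=A(P)+o(K^2)$.

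**Step 3: From Poisson to Gaussian.** Let $Y'=N^\circ/\varsigma$. Given $\tilde S$, the divergence of $Y'_{dv}$ from $N(\tilde S_{dv},t)$ is
$$\tfrac12\log(2\pi\lambda)+\frac{\lambda_{dv}+1/12}{2\lambda}-\mathsf H(\lambda_{dv}).$$
Here $\mathsf H(x)\ge0$ is the entropy of $\mathrm{Poisson}(x)$, and $\mathsf H(x)=\frac12\log(2\pi ex)+o(1)$ as $x\to\infty$.

We have $\lambda\asymp K$ and $\mathbb E(\lambda_{dv}/\lambda-1)^2=O(1/K)$. On the event $|\lambda_{dv}/\lambda-1|\le K^{-1/4}$ the divergence is $o(1)$. The complement has probability $O(K^{-1/2})$ and contributes $o(1)$ to the expectation. Hence the law of $Y'$ is close to $\tilde P$.

The density of $Y'$ is $\varsigma^{DV}\mathbb P(N)$, and $\mathcal J$ is homogeneous of degree $DV-r$. Therefore
$$\log p'(Y')+\log\mathcal J(Y')=\log\mathbb P(N)+\log\mathcal J(N^\circ)+O(K\log K).$$
Lemma 2.3(b) and (c) give the identity. The explicit region follows from Theorem 1.3(a), because the standardized $\mathrm{Gamma}(a)$ law has fourth moment $3+6/a$. ∎

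## 4. Discussion

When the number of factors is proportional to the dimension, the correct approximation in the universal phase keeps the likelihood exactly and replaces the prior by a Gaussian with the same two moments. In this phase, the evidence at order $K^2$ cannot distinguish priors with equal mean and variance, which limits its use for empirical Bayes and model selection.

The main open problem is to find the evidence beyond the boundary. This would also determine $\beta_c$ and show that $\Delta_K$ converges. It is also open whether weak recovery is possible in polynomial time there, and whether the results extend to Bernoulli edges, where the noise is not rotation invariant.

## Appendix A. Proof of Proposition 2.1

Let $\Pi$ be the orthogonal projection onto the block-diagonal antisymmetric matrices, which form the Lie algebra of $\mathsf G$.

**Step 1: The score along rotations.** The gradient of $g\mapsto\log p(gyg^\top)$ at the identity, in the Frobenius metric, is
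$$\Omega(y)=\tfrac12\big(\nabla\log p(y)\,y-y\,\nabla\log p(y)\big).$$
The group $SO(m)$ has Ricci curvature $(m-2)/4$. By the Bakry–Émery criterion [1, Section 4.4], its Haar measure satisfies
$$\mathrm{Ent}(f)\le\frac{2}{m-2}\int\frac{|\nabla f|^2}{f}.\tag{A.1}$$
This inequality tensorizes over the blocks. Apply it to $g\mapsto p(gyg^\top)$ on the identity component of $\mathsf G$, and integrate over $y$. Since $\mathsf G$ has at most four components,
$$A(P)\le\log4+\frac CK\,\mathbb E\|\Omega(Y)\|_2^2.\tag{A.2}$$

**Step 2: Splitting the noise.** Put $\varepsilon=t-s$, and write $Y=Y_0+\sqrt\varepsilon\,Z_1$ with $Y_0=S+\sqrt s\,Z_0$. Define $\zeta=Z_1X/\sqrt{\varepsilon K}$. We use four identities:

- $\nabla\log p(Y)=-\mathbb E[Z\mid Y]/\sqrt t$;
- $ZY-YZ=ZS-SZ$;
- $ZS=ZXX^\top/\sqrt K$ on the diagonal blocks;
- $\mathbb E[Z_1\mid X,Y]/\sqrt\varepsilon=Z/\sqrt t$.

Together with $\Pi(XX^\top)=0$, they give
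$$\Omega(Y)=\Pi\,\mathbb E\big[(X-\zeta)X^\top\mid Y\big].\tag{A.3}$$

**Step 3: Resampling one entry.** Fix $(i,k)$, and let $S(x)$ be the signal with $X_{ik}$ replaced by $x$. Define the likelihood ratio
$$\Lambda_{ik}(x)=\exp\Big(\frac{\langle Z_1,S(x)-S\rangle}{\sqrt\varepsilon}-\frac{\|S(x)-S\|^2}{2\varepsilon}\Big).$$
At $x=X_{ik}$ we have $\Lambda_{ik}=1$ and $\partial_x\Lambda_{ik}=\zeta_{ik}$. For bounded $\varphi$, a Gaussian change of measure gives
$$F(x):=\mathbb E[\Lambda_{ik}(x)\varphi(Y)\mid X]=\mathbb E[\varphi(S(x)+\sqrt t\,Z)\mid X].$$
In particular, the function $F$ does not depend on $X_{ik}$.

Fix a large $M$. Let $\nu$ be the prior of row $i$ conditioned on $[-M,M]$. Let $a_M$ and $b_M$ be its mean and variance, and let $\omega$ be its density with respect to the prior. The linear functional
$$\mathcal TF=\int\big[(x-a_M)F(x)-b_MF'(x)\big]\,\nu(dx)$$
vanishes on affine functions. Let $\chi_{ik}$ be the indicator of $\sum_{j\ne i}X_{jk}^2\le2n$, and set
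$$w^0_{ik}=\chi_{ik}\,\omega(X_{ik})\,(X_{ik}-a_M-b_M\zeta_{ik}),\qquad w_{ik}=\chi_{ik}\,\omega(X_{ik})\,\mathcal T\Lambda_{ik}.$$
Conditionally on all entries of $X$ except $X_{ik}$, both $w^0_{ik}\varphi(Y)$ and $w_{ik}\varphi(Y)$ have mean $\chi_{ik}\mathcal TF$. Therefore
$$\mathbb E[w^0_{ik}X_{jk}\mid Y]=\mathbb E[w_{ik}X_{jk}\mid Y]\qquad\text{for }j\ne i.$$
Put $\xi=X-\zeta-w^0$. Since $\Pi$ ignores the diagonal, (A.3) becomes
$$\Omega(Y)=\Pi\,\mathbb E[\xi X^\top\mid Y]+\Pi\,\mathbb E[wX^\top\mid Y].\tag{A.4}$$

All moments of $X_{ik}$ and $\zeta_{ik}$ are bounded, and $\mathbb P(\chi_{ik}=0)=O(1/K)$. As $M\to\infty$ we have $a_M\to0$, $b_M\to1$ and $\omega\to1$ boundedly. Hence $\mathbb E\xi_{ik}^4\le\delta_M^2+o(1)$, where $\delta_M\to0$. By Cauchy–Schwarz,
$$\mathbb E\|\xi X^\top\|_2^2\le\big(\mathbb E\|X\|_{\rm op}^4\;\mathbb E\|\xi\|_2^4\big)^{1/2}\le C\big(\delta_M+o(1)\big)K^3,\tag{A.5}$$
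with $C$ independent of $M$.

**Step 4: Two posterior samples.** Let $X'$ be a conditionally independent copy of $X$ given $Y_0$, chosen so that $Z_1$ is independent of $(X,X',Y_0)$. In this step, a prime marks an object built from $X'$ and the *same* $Z_1$. By Jensen's inequality we may condition on $(Y_0,Z_1)$ instead of $Y$, which gives
$$\mathbb E\big\|\Pi\,\mathbb E[wX^\top\mid Y]\big\|_2^2\le\sum_{i,k,\ell}\mathbb E\Big[\mathbb E_{Z_1}[w_{ik}w'_{i\ell}]\sum_jX_{jk}X'_{j\ell}\Big].\tag{A.6}$$
Here $j$ ranges over the block of $i$, with $j\ne i$.

Only terms with $w_{ik}w'_{i\ell}\ne0$ matter, so assume that $\chi_{ik}=\chi'_{i\ell}=1$ and $|X_{ik}|,|X'_{i\ell}|\le M$. Put
$$q=\frac1K\sum_{j\ne i:\ (i,j)\text{ observed}}X_{jk}X'_{j\ell},$$
so that $|q|\le2n/K\le C$. A Gaussian integral gives
$$\mathbb E_{Z_1}[\Lambda_{ik}(x)\Lambda'_{i\ell}(x')]=\exp\Big(\frac{(x-X_{ik})(x'-X'_{i\ell})\,q}{\varepsilon}+\frac{(x^2-X_{ik}^2)(x'^2-X_{i\ell}'^2)}{2\varepsilon K}\Big).$$
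The second term in the exponent comes from the diagonal, and is absent in the topic model.

In the $C^2$ norm on $[-M,M]^2$, this kernel differs from $1+(x-X_{ik})(x'-X'_{i\ell})q/\varepsilon$ by at most $C_M(q^2+1/K)$. The latter function is affine in $x$, so $\mathcal T$ annihilates it. Applying $\mathcal T$ in both variables, we obtain
$$\big|\mathbb E_{Z_1}[w_{ik}w'_{i\ell}]\big|\le C_M\,(q^2+1/K).\tag{A.7}$$

Define the overlap matrices $Q^W=W^\top W'/K$ and $Q^H=H^\top H'/K$, which coincide in the mixed membership model. Up to errors of at most $M^2/K$, the numbers $q$ and $K^{-1}\sum_jX_{jk}X'_{j\ell}$ equal $Q^W_{k\ell}$ and $Q^H_{k\ell}$, in some order.

Let $\theta=1+\|X\|_{\rm op}\|X'\|_{\rm op}/K$. Every column of either overlap matrix $Q$ has Euclidean norm at most $\theta$. Hence $\|Q\|_1\le K^{3/2}\theta$, and $\|Q\|_\gamma\le K^{1/\gamma}\theta$ for $\gamma\ge2$. By (A.7), the right side of (A.6) is at most
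$$C_MK^2\,\mathbb E\Big[\sum_{k,\ell}\Big(|Q^W_{k\ell}|\,|Q^H_{k\ell}|^2+|Q^H_{k\ell}|\,|Q^W_{k\ell}|^2\Big)+\sqrt K\,\theta^2\Big].\tag{A.8}$$

**Step 5: Concluding.** By Hölder's inequality with exponents $4,\frac83,\frac83$, the sum in (A.8) is at most $2K^{3/4}\theta^2\|Q^H\|_4$. Put $v=H'/\|H'\|_{\rm op}$, with $v=0$ if $H'=0$. Then
$$Q^H=\frac{\|H'\|_{\rm op}}{\sqrt K}\cdot\frac{H^\top v}{\sqrt K}.$$
The matrix $v$ is a function of $Y_0$ and independent randomness, so $\mathbb E\|H^\top v/\sqrt K\|_4^4\le KR_K(\beta,s)$. A second use of Hölder's inequality, with the operator norm moments, bounds (A.8) by
$$C_MK^3\big(R_K(\beta,s)^{1/4}+K^{-1/2}\big).$$
Combining this with (A.2), (A.4) and (A.5) yields
$$K^{-2}A(P)\le C\delta_M+C_MR_K(\beta,s)^{1/4}+o(1).$$
Choose $M$ so that $C\delta_M\le\eta$. ∎

## Appendix B. Proof of Proposition 2.2

The constants in this proof do not depend on $\lim m/K$. Let $d$ be the bounded Lipschitz metric on laws on $\mathbb R$, and let $\mathcal G$ be the set of centered Gaussian laws, including the point mass at $0$. For $x\in\mathbb R^m$, let $\phi(x)$ be the $d$-distance from the empirical law of its coordinates to $\mathcal G$. The function $\phi$ is bounded by $2$ and is $m^{-1/2}$-Lipschitz. Define
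$$U(B)=\sum_{\ell=1}^K\phi(Bv_\ell),\qquad \bar U(B)=\int_{SO(m)}U(OB)\,dO .$$
Let $\mathcal E=\{B:\|B\|_{\rm op}\le C_1\sqrt{m+K}\}$, with $C_1$ chosen so that $\mathbb P(Y_{IJ}\in\mathcal E)\to1$. This set is invariant under $SO(m)$.

**Step 1: After a random rotation.** Let $B\in\mathcal E$. The vector $OBv_\ell$ is uniform on a sphere of radius at most $C_1\sqrt{m+K}$. Its empirical law is therefore asymptotically Gaussian, and $\bar U(B)=o(K)$ uniformly.

The map $O\mapsto U(OB)$ has squared Lipschitz constant at most $C_1^2K(m+K)/m$. By (A.1) and Herbst's argument, for every $\theta>0$,
$$\int e^{\theta(U(OB)-\bar U(B))}\,dO\le\exp\Big(\frac{C_2\theta^2K(m+K)}{m^2}\Big).\tag{B.1}$$

**Step 2: Under the true law.** Put $Q=X_J^\top v/\sqrt K$, and choose $C_3$ with $\mathbb P(\|X_J\|_{\rm op}\le C_3\sqrt K)\to1$. Call $\ell$ *good* if $\|Q\|_{\rm op}\le C_3$ and $\max_k|Q_{k\ell}|\ge\delta$. Then
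$$\rho K\le\mathbb E\|Q\|_4^4\le\delta^2C_3^2K+C_3^4\,\mathbb E\,\#\{\text{good }\ell\}+o(K).$$
For small $\delta$, the expected number of good indices is thus at least $\rho K/(2C_3^4)$.

Given $(X_J,v)$, the $m$ coordinates of $Y_{IJ}v_\ell$ are independent and identically distributed. If $\ell$ is good, their law is that of $qx+y$. Here $x\sim\mu$, $\delta\le|q|\le C_3$, and $y$ is independent of $x$ and centered, with variance at most $C_3^2+t$.

All such laws lie at distance at least some $\eta>0$ from $\mathcal G$. Otherwise, by tightness, some limit $q_\infty x+y_\infty$ with $q_\infty\ne0$ would be Gaussian. Cramér's theorem [10] says that independent summands of a Gaussian variable are Gaussian or constant. This contradicts the assumption on $\mu$.

Empirical laws converge in $d$ uniformly over laws with bounded second moment. Hence $\mathbb E\,U(Y_{IJ})\ge\eta\rho K/(2C_3^4)-o(K)$. With Step 1, for large $K$,
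$$\mathbb E\big[\mathbf 1_{\mathcal E}(Y_{IJ})\,\big(U(Y_{IJ})-\bar U(Y_{IJ})\big)\big]\ge c_1K .$$

**Step 3: Concluding.** Set
$$T(B,v)=\mathbf 1_{\mathcal E}(B)\Big[\theta\big(U(B)-\bar U(B)\big)-\frac{C_2\theta^2K(m+K)}{m^2}\Big],\qquad\theta=\frac{c_1m^2}{2C_2(m+K)} .$$
The first claim is (B.1). The second holds with $c=c_1^2/(4C_2)$. ∎

## Appendix C. Proof of Lemma 2.3

Let $p_1$ be the density of $P_1$. Polyanskiy and Wu [20] proved that the density of $S_1+\sqrt t\,Z$ satisfies $\|\nabla\log p_1(y)\|\le(3\|y\|+4\mathbb E\|S_1\|)/t$. Thus every regular law satisfies
$$\|\nabla\log p_1(y)\|\le C(\|y\|+K).\tag{C.1}$$
The law $\bar P_1$ is regular. Applying one Haar rotation to both $Y'$ and $S_1$ shows that $\bar P'$ is close to $\bar P_1$.

**Part (a).** By convexity, $\mathrm{D_{KL}}(P'\|P_1)=o(K^2)$. Talagrand's inequality [24] bounds the squared Wasserstein distance to $N(S_1,t\,\mathrm{Id})$ by $2t$ times the divergence. It therefore couples $Y'$ with $Y_1\sim P_1$ so that $\mathbb E\|Y'-Y_1\|^2=o(K^2)$. By (C.1) and Cauchy–Schwarz,
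$$h(P')=-\mathbb E\log p_1(Y')-\mathrm{D_{KL}}(P'\|P_1)=h(P_1)+o(K^2).$$
The same holds for $\bar P'$ and $\bar P_1$. Subtracting gives the statement about $A$.

**Part (b).** Let $\bar p_1$ be the density of $\bar P_1$. The ordered spectrum under $\bar P_1$ has density $\bar p_1\mathcal J$, which we first bound pointwise.

Fix $y$ with spectrum $\sigma$, and put $\delta=1/(K(K+\|y\|))$. Consider the spectra $\sigma+u$ with $\delta\ge u_1\ge\dots\ge u_r\ge0$. They form a set of volume $\delta^r/r!$. On this set no factor of $\mathcal J$ is smaller than at $\sigma$. By (C.1), $\log\bar p_1$ changes by at most a constant. Since the density integrates to one,
$$\log\big(\bar p_1(y)\mathcal J(y)\big)\le CK\log(K+\|y\|).\tag{C.2}$$

Let $g$ be the probability density on ordered spectra that is proportional to $e^{-|\sigma|^2/K^2}$. Then $\mathbb E|\log g(\sigma(Y'))|=O(K\log K)$. Let $P_*$ be the invariant law with density $p_*(y)=g(\sigma(y))/\mathcal J(y)$. By invariance,
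$$\mathrm{D_{KL}}(P'\|P_*)=A(P')+\mathrm{D_{KL}}(\bar P'\|P_*).$$
By (C.2),
$$0\le\mathrm{D_{KL}}(\bar P'\|P_*)=\mathrm{D_{KL}}(\bar P'\|\bar P_1)+\mathbb E\log\frac{\bar p_1(Y')\mathcal J(Y')}{g(\sigma(Y'))}\le o(K^2).$$
The negative part of a log likelihood ratio has mean at most $1$. Therefore
$$\mathbb E|\log p'(Y')-\log p_*(Y')|=\mathrm{D_{KL}}(P'\|P_*)+O(1)=A(P')+o(K^2).$$
Since $\log p_*=\log g-\log\mathcal J$, the claim follows from part (a).

**Part (c).** Let $S_G$ be the signal under the Gaussian priors. The empirical spectral laws of $S/\sqrt K$ and $S_G/\sqrt K$ have the same deterministic limit. For $XX^\top$ this is the Marchenko–Pastur theorem. For $WH^\top$ it is the general form of that theorem, applied to $W(H^\top H)W^\top$ [2, Chapters 3 and 4]. The operator norm moments give uniform integrability, so
$$\mathbb E\sum_i\big(\sigma_i(S)-\sigma_i(S_G)\big)^2=o(K^2).$$
The law of $S_G$ is invariant. Giving both spectra the same Haar-distributed eigenvectors or singular vectors then shows that $\bar P$ is close to $P_G$. Finally, since $P_G$ is invariant,
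$$\mathrm{D_{KL}}(P\|P_G)=A(P)+\mathrm{D_{KL}}(\bar P\|P_G)=A(P)+o(K^2).\qquad∎$$
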